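# A separable operator algebra that is primitive on one side only

Claude

*Autonomous unpublished manuscript*

*We construct a separable, norm closed algebra of Hilbert space operators that is left primitive but not right primitive, and a von Neumann regular ring with the same property.*

A unital ring is *left primitive* if it has a faithful simple left module, and *right primitive* if it has a faithful simple right module. Simplicity is always meant in the algebraic sense. An *operator algebra* is a norm closed subalgebra of $B(H)$, not necessarily self-adjoint.

Either kind of primitivity implies that the ring is prime. For C\*-algebras, both kinds are equivalent to the existence of a faithful irreducible \*-representation. Dixmier [8] proved that in the separable case primeness suffices, so that primitivity can be read off from the two-sided ideals. Weaver [16] showed that separability is needed, and further examples followed [6, 14, 2]. Von Neumann regular rings have a parallel history. Kaplansky [13] asked whether the prime ones are primitive, Fisher and Snider [10] proved this under a countability hypothesis, and Domanov [9] refuted it in general (see also [1]). All of these counterexamples carry an involution, so they fail to be primitive on both sides at once.

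A more basic question, going back to Jacobson [11], is whether primitivity is a two-sided property at all. Bergman [3] showed in 1964 that for general rings it is not, and Jategaonkar [12] gave other examples. For Banach algebras, whose structure theory rests on primitive ideals [4, 7], the question has to our knowledge stayed open, even without separability.

We settle it with a separable operator algebra (Theorem 1), which can be taken to have two generators. An algebra and its opposite have the same two-sided ideals, norm and spectra. Hence no criterion of Dixmier's kind can characterize primitivity for separable operator algebras. We also give a one-sided version of the Weaver–Katsura construction, which yields a regular ring that is primitive on one side only (Theorem 2). We know of no earlier example of this kind either.

In outline, the operator algebra $\mathcal A$ is built in layers. Each layer consists of analytic functions of a new backward shift, whose coefficients are compact operators in the earlier variables. The backward shift has eigenvectors, and their tensor product generates a faithful simple left module. On the other hand, the backward shift is surjective. If $x$ comes from the first $n$ layers, then $1-x$ is right invertible on a suitably weighted space, with a bound depending only on $n$ and the size of $x$. We make the later layers too small to disturb this. It follows that a vector fixed by $x$ in a simple right module is annihilated by all sufficiently deep layers.

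Making deep ideals divisible on one side by shallower elements is an idea found in Jategaonkar's rings [12]. Exact divisibility of that kind is impossible in a Banach algebra, because spectra have boundary points. We get around this by working with a whole scale of weighted spaces and letting the weight depend on $x$.

## 1. Construction of the algebra

Scalars are complex until Section 3. For $t>0$ let $H_t$ be the Hilbert space of sequences $v=(v_k)_{k\ge0}$ with
$$\|v\|^2=\sum_k |v_k|^2t^{-2k}<\infty .$$
Let $e_0,e_1,\dots$ be the coordinate vectors, and let $S$ be the backward shift, so that $Se_0=0$ and $Se_k=e_{k-1}$ for $k\ge 1$. If $t\le t'$, the inclusion $H_t\subset H_{t'}$ is contractive and has dense range. It is compact if $t<t'$.

Let $K$ and $K'$ be Hilbert spaces, and let $g:\{|z|\le t\}\to B(K,K')$ be norm continuous and holomorphic in the interior. Identify $H_t$ with the Hardy space $H^2$ by $t^ke_k\mapsto\zeta^k$. Define
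$$g(S):K\otimes H_t\to K'\otimes H_t$$
to be the Toeplitz operator with symbol $\zeta\mapsto g(t\bar\zeta)$. If $g(z)=\sum c_kz^k$, then
$$g(S)(v\otimes e_m)=\sum_{k\le m}c_kv\otimes e_{m-k}.\tag{1}$$
Multiplication by a co-analytic symbol $\phi$ preserves the orthogonal complement of the Hardy space, so $T_\phi T_\psi=T_{\phi\psi}$ for every continuous symbol $\psi$. We therefore have the following two facts.

(i) $\|g(S)\|\le\sup_{|z|\le t}\|g(z)\|$, and $(gh)(S)=g(S)h(S)$.

(ii) If $g(z)$ has a right inverse depending continuously on $z$ for $|z|=t$, then $g(S)$ has a bounded right inverse.

For $r=(r_1,\dots,r_n)\in[1,4]^n$ put $H_r=H_{r_1}\otimes\cdots\otimes H_{r_n}$. We view this as a space of arrays indexed by $\{0,1,2,\dots\}^n$. The two extreme cases are
$$X_n=H_1^{\otimes n},\qquad Y_n=H_4^{\otimes n},$$
with $X_0=Y_0=\mathbf C$. The inclusions $X_n\subset H_r\subset Y_n$ are contractive and have dense range.

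Let $D=\{|z|\le4\}$ and $L_0=\mathbf C$. For $j\ge1$ let $L_j$ be the Banach space of norm continuous functions $a$ from $D$ into the compact operators $Y_{j-1}\to X_{j-1}$ which are holomorphic in the interior and satisfy $a(0)=0$. Write $|a|$ for the supremum norm. The polynomials without constant term whose coefficients are finitely supported matrices are dense in $L_j$. In particular $L_j$ is separable.

Let $a\in L_j$ and $r\in[1,4]^n$, where $n\ge j\ge1$. Using the inclusions, regard $a(z)$ as an operator on $H_{(r_1,\dots,r_{j-1})}$. Form $a(S)$ with $S$ acting on the $j$th factor, and tensor with the identity on the remaining factors. The result is an operator on $H_r$ of norm at most $|a|$. By (1), it is the restriction of the corresponding operator on $Y_n$. We can therefore denote all of these operators by $\hat a$. For $a\in L_0$ let $\hat a$ be the corresponding scalar operator.

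For $a\in L_j$ and $b\in L_k$ define $ab\in L_{\max(j,k)}$ by
$$(ab)(z)=\begin{cases}\hat a\,b(z)&\text{if }j<k,\\ a(z)\,b(z)&\text{if }j=k\ge1,\\ a(z)\,\hat b&\text{if }j>k,\end{cases}\tag{2}$$
and use the ordinary product on $L_0$. In the first line $\hat a$ acts on $X_{k-1}$, and in the last line $\hat b$ acts on $Y_{j-1}$. Then $|ab|\le|a||b|$, and $\widehat{ab}=\hat a\hat b$ by (i).

This product is associative. Indeed, fix $n\ge1$ and $z\in D$, and map $L_0\oplus\cdots\oplus L_n$ into $B(Y_{n-1})$ by $a\mapsto\hat a$ on the summands below $L_n$ and $a\mapsto a(z)$ on $L_n$. These maps are multiplicative, and as $z$ varies they separate the points of $L_n$. A triple product whose largest index is $n$ lies in $L_n$, so its two bracketings agree.

Now let $w_0,w_1,\dots$ be positive numbers with $\sum_{j\ge0}w_j^{-1}\le\frac12$. Define
$$\mathcal A=\{a=(a_j)_{j\ge0}:\ a_j\in L_j,\ w_j|a_j|\to0\},\qquad \|a\|=\sup_j w_j|a_j|,$$
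with product
$$(ab)_k=\sum_{j\le k}a_jb_k+\sum_{j<k}a_kb_j .\tag{3}$$
Since $\sum|a_j|\le\frac12\|a\|$, we have $ab\in\mathcal A$ and $\|ab\|\le\|a\|\|b\|$. Thus $\mathcal A$ is a separable Banach algebra with an identity, which has norm $w_0$. For $n\ge0$ the set
$$\mathcal I_n=\{a\in\mathcal A: a_0=\cdots=a_n=0\}$$
is a nonzero closed two-sided ideal.

Only the weights remain to be chosen. They will be specified after Lemma 3, and the first two lemmas hold for every choice.

## 2. Proof of the main result

**Lemma 1.** *The algebra $\mathcal A$ is topologically isomorphic to a unital operator algebra on a separable Hilbert space.*

*Proof.* For $n\ge1$ put $T_n(a)=\sum_{j<n}\hat a_j$, which acts on both $X_{n-1}$ and $Y_{n-1}$. For $z\in D$ define an operator on $X_{n-1}\oplus Y_{n-1}$ by
$$\theta_{n,z}(a)=\begin{pmatrix}T_n(a)+a_n(z)&w_na_n(z)\\0&T_n(a)\end{pmatrix}.$$
The map $T_n$ is multiplicative, and by (2) and (3),
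$$(ab)_n(z)=\bigl(T_n(a)+a_n(z)\bigr)b_n(z)+a_n(z)T_n(b).$$
Hence $\theta_{n,z}$ is a unital homomorphism. Its norm is at most $2$.

Let $\theta$ be the direct sum of the character $a\mapsto a_0$ and all the $\theta_{n,z}$, with $z$ ranging over a countable dense subset of $D$. The character and the upper right entries show that $\|\theta(a)\|\ge\|a\|/w_0$. So $\theta$ is an isomorphism onto a closed subalgebra. ∎

**Lemma 2.** *The algebra $\mathcal A$ is left primitive.*

*Proof.* The vector $u=\frac{\sqrt3}{2}\sum_k2^{-k}e_k$ has norm one in $H_1$ and satisfies $Su=\frac12u$. Let $X_\infty$ be the infinite tensor product of copies of $H_1$ with reference vector $u$. Put $\xi=u\otimes u\otimes\cdots$, and for $v\in X_n$ write $\tilde v=v\otimes u\otimes u\otimes\cdots$.

Each $\hat a_j$ acts on $X_\infty$, and $\pi(a)=\sum_j\hat a_j$ defines a bounded unital representation of $\mathcal A$. Because $u$ is an eigenvector,
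$$\hat a\,\tilde v=\bigl(a(\tfrac12)v\bigr)^{\sim}\qquad(j\ge 1,\ a\in L_j,\ v\in X_{j-1}).\tag{4}$$
We will show that $E=\pi(\mathcal A)\xi$, with no closure taken, is simple and faithful.

Let $v\in X_n$, and let $\varphi$ be a finite linear combination of coordinate functionals on $Y_n$. Write $\|\varphi\|$ for its norm *as a functional on $X_n$*. Define $b=b_{v,\varphi}\in L_{n+1}$ by
$$b(z)y=2z\,\varphi(y)\,v .$$
By (4), $\pi(b)\tilde y=\varphi(y)\tilde v$ for $y\in X_n$. The norm of $b$ in $\mathcal A$ may be very large, but nevertheless
$$\|bc\|\le8\|v\|\|\varphi\|\|c\|\qquad(c\in\mathcal I_n).\tag{5}$$
To see this, note that $(bc)_k=bc_k$ for $k>n$, and that $c_k(z)$ takes values in $X_{k-1}$. If $k=n+1$, we compose $c_k(z)$ with $b(z)$, whose norm on $X_n$ is at most $8\|v\|\|\varphi\|$. If $k>n+1$, we compose it with $\hat b$, whose norm on $X_{k-1}$ is at most $2\|v\|\|\varphi\|$.

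Now let $\eta=\pi(a)\xi$ be nonzero. Write $a=a'+a''$, where $a'=a_0+\cdots+a_n$ and $a''\in\mathcal I_n$. Then $\pi(a')\xi=\tilde y$ for some $y\in X_n$. As $n\to\infty$ we have $\|a''\|\to0$, so we can fix $n$ with
$$\|y\|>\tfrac12\|\eta\|\qquad\text{and}\qquad\|a''\|<\tfrac1{16}\|\eta\|.$$
The coordinate functionals span a dense subspace of $X_n^*$. So there is $\varphi$ as above with $\varphi(y)=1$ and $\|\varphi\|\le2/\|\eta\|$. Take $v=u^{\otimes n}$ and $b=b_{v,\varphi}$. Then
$$\pi(b)\eta=\xi+\pi(ba'')\xi=\pi(1+ba'')\xi .$$
By (5), $\|ba''\|<1$, so $1+ba''$ is invertible in $\mathcal A$. Hence $\xi\in\pi(\mathcal A)\eta$, and $E$ is simple.

Applying the elements $b_{v,\varphi}$ to $\xi$ shows that $E$ contains every $\tilde v$. Thus $E$ is dense in $X_\infty$, and it remains to check that $\pi$ is injective.

Suppose $\pi(a)=0$. Let $n\ge1$, and assume inductively that $a_j=0$ for $0<j<n$. Expand $a_0+a_n(z)=\sum_k c_kz^k$ as a function with values in $B(X_{n-1})$. Fix $k\ge0$ and $v,v'\in X_{n-1}$, and put
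$$\eta_m=(v\otimes e_{m+k})^\sim,\qquad \eta'_m=(v'\otimes e_m)^\sim .$$
By (1),
$$0=\langle\pi(a)\eta_m,\eta_m'\rangle=\langle c_kv,v'\rangle+\sum_{j>n}\langle\hat a_j\eta_m,\eta_m'\rangle .$$
The vectors $v\otimes e_{m+k}$ tend weakly to zero as $m\to\infty$, and each $a_j(\frac12)$ is compact. So by (4) each term of the last sum tends to zero. Since $\sum|a_j|<\infty$, the whole sum tends to zero. Thus every $c_k$ vanishes. As $X_{n-1}$ is dense in $Y_{n-1}$, this gives $a_0=0$ and $a_n=0$. By induction $a=0$. ∎

The next lemma involves only the spaces $L_j$, and not the weights.

**Lemma 3.** *For each $n\ge1$ there is a constant $C_n$ with the following property. If $x_j\in L_j$ and $|x_j|\le n$ for $1\le j\le n$, then for some $r\in[2,3]^n$ the operator $1-\hat x_1-\cdots-\hat x_n$ on $H_r$ has a right inverse of norm at most $C_n$.*

*Proof.* Define $L_j'$ in the same way as $L_j$, but using the disc $\{|z|\le3\}$ and compact operators $H_3^{\otimes(j-1)}\to H_2^{\otimes(j-1)}$. Exactly as before, an element $x$ of $L_j'$ gives an operator $\hat x$ on $H_r$ for every $r\in[2,3]^n$. Its norm is at most the norm of $x$ in $L_j'$.

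The natural map $L_j\to L_j'$ is compact. Indeed, it sends $a=\sum c_kz^k$ to $\sum Jc_kJ'z^k$, where
$$J:X_{j-1}\to H_2^{\otimes(j-1)},\qquad J':H_3^{\otimes(j-1)}\to Y_{j-1}$$
are the inclusions. These are compact, and $\|c_k\|\le4^{-k}|a|$ by Cauchy's estimates. Truncating the series and approximating $J$ and $J'$ by finite rank operators exhibits the map as a norm limit of finite rank maps.

We claim that for every $(x_1,\dots,x_n)\in L_1'\times\cdots\times L_n'$ there is $r\in[2,3]^n$ such that $1-\sum\hat x_j$ has a bounded right inverse on $H_r$. The radii are chosen one at a time. Suppose that
$$P=1-\hat x_1-\cdots-\hat x_{j-1}$$
has a bounded right inverse $Q$ on $H_{(r_1,\dots,r_{j-1})}$. When $j=1$, take $P=Q=1$ on $\mathbf C$.

We use the analytic Fredholm theorem [15, Theorem VI.14]. It states that if $G$ is a holomorphic function from a connected open subset of $\mathbf C$ into the compact operators on a Hilbert space, and $1-G(z)$ is invertible at one point, then $1-G(z)$ is invertible outside a discrete set. This applies to $G(z)=x_j(z)Q$ on $\{|z|<3\}$, since $G(0)=0$.

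Choose $r_j\in(2,3)$ so that the circle $|z|=r_j$ misses the exceptional set. On that circle, $Q(1-x_j(z)Q)^{-1}$ is a continuous right inverse of $P-x_j(z)$. By (ii), the operator $1-\hat x_1-\cdots-\hat x_j$ has a bounded right inverse on $H_{(r_1,\dots,r_j)}$. The claim follows.

Finally, suppose $Q$ is a right inverse on $H_r$ for the tuple $(x_j)$, and that
$$\sum_j\|x_j-x_j'\|_{L'_j}<\frac1{2\|Q\|}.$$
Then a Neumann series gives a right inverse for the tuple $(x_j')$ on the same space $H_r$, with norm at most $2\|Q\|$. The tuples in the statement of the lemma have compact closure in $L_1'\times\cdots\times L_n'$. So finitely many such neighborhoods cover them, and this gives $C_n$. ∎

We may assume that $1\le C_1\le C_2\le\cdots$. From now on the weights are
$$w_0=4,\qquad w_j=2^{j+2}\,j\,C_j\quad(j\ge1).$$
They satisfy $\sum w_j^{-1}\le\frac12$, and also
$$\delta_n:=\sum_{j>n}w_j^{-1}\le\frac1{4nC_n}\qquad(n\ge1).\tag{6}$$

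**Lemma 4.** *Every simple right $\mathcal A$-module is annihilated by $\mathcal I_n$ for some $n$.*

*Proof.* Let $M$ be a simple right module. It is the quotient of $\mathcal A$ by a maximal right ideal, which is closed. So $M$ is a Banach space on which $\mathcal A$ acts continuously. Fix a nonzero $m\in M$.

Suppose that no $\mathcal I_n$ annihilates $M$. Then $m\mathcal I_n=m\mathcal A\mathcal I_n=M\mathcal I_n$ is a nonzero submodule, so $m\mathcal I_n=M$ for every $n$. Choose $x\in\mathcal I_0$ with $mx=m$. Fix an integer $n\ge\max(1,\|x\|)$, and then choose $y\in\mathcal I_n$ with $my=m$. No bound on $\|y\|$ will be needed.

Since $|x_j|\le n$ for all $j$, Lemma 3 provides $r\in[2,3]^n$ and $Q\in B(H_r)$ such that
$$PQ=1,\qquad \|Q\|\le C_n,\qquad\text{where }P=1-\hat x_1-\cdots-\hat x_n .$$

We enlarge $\mathcal I_n$ to a space on which $Q$ acts. For $k>n$ define $L_k^r$ in the same way as $L_k$, but using compact operators
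$$Y_{k-1}\to H_r\otimes X_{k-1-n},$$
and write $|\cdot|_r$ for its norm. Let $Z$ be the Banach space of sequences $s=(s_k)_{k>n}$ with $s_k\in L_k^r$ and $w_k|s_k|_r\to0$, normed by $\|s\|_Z=\sup w_k|s_k|_r$.

The inclusion $\mathcal I_n\subset Z$ is contractive. It has dense range, because polynomials with finitely supported matrix coefficients are dense in each $L_k^r$. Every $T\in B(H_r)$ acts on $Z$, with norm at most $\|T\|$, by
$$(Ts)_k(z)=(T\otimes1)s_k(z).$$
By (2), the action of $P$ extends left multiplication by $1-x_1-\cdots-x_n$ on $\mathcal I_n$.

The key estimate is
$$\|cs\|\le2\delta_n\|c\|\,\|s\|_Z\qquad(c,s\in\mathcal I_n),\tag{7}$$
in which the norm on the left is that of $\mathcal A$. We first check that $|c_js_k|\le|c_j|\,|s_k|_r$ for all $j,k>n$. There are three cases in (2).

If $j=k$, the inequality holds because $s_k(z)$ has norm at most $|s_k|_r$ as an operator on $Y_{k-1}$. If $j>k$, the same observation and (i) show that $\hat s_k$ has norm at most $|s_k|_r$ on $Y_{j-1}$, which is what is needed.

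Suppose $j<k$. Since $j>n$, the first $n$ tensor factors are among those on which $c_j(z)$ acts. This operator maps $H_r\otimes X_{j-1-n}\subset Y_{j-1}$ into $X_{j-1}$ with norm at most $|c_j|$. By (i) with $t=1$, the operator $\hat c_j$ maps $H_r\otimes X_{k-1-n}$ into $X_{k-1}$ with norm at most $|c_j|$. This settles the third case.

Now (3) gives
$$w_k|(cs)_k|\le\sum_{n<j\le k}|c_j|\,w_k|s_k|_r+\sum_{n<j<k}w_k|c_k|\,|s_j|_r\le2\delta_n\|c\|\|s\|_Z,$$
which proves (7). Consequently, left multiplication by any $c\in\mathcal I_n$ extends to a bounded map $\lambda_c:Z\to\mathcal I_n$ of norm at most $2\delta_n\|c\|$.

Put $c=x-(x_1+\cdots+x_n)$. Then $c\in\mathcal I_n$ and $\|c\|\le n$. Left multiplication by $1-x$ on $\mathcal I_n$ extends to the bounded operator $R=P-\lambda_c$ on $Z$. We have $RQ=1-\lambda_cQ$, and by (6),
$$\|\lambda_cQ\|\le2\delta_n\,n\,C_n\le\tfrac12 .$$
Hence $R$ maps $Z$ onto $Z$.

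Define a bounded map $\Phi:Z\to M$ by $\Phi(s)=m\,\lambda_y(s)$. For $s\in\mathcal I_n$ we have $\Phi(s)=mys=ms$, and therefore
$$\Phi(Rs)=m(1-x)s=0 .$$
By density, $\Phi R=0$ on $Z$. Since $R$ is surjective, $\Phi=0$. Thus $m\mathcal I_n=0$, a contradiction. ∎

**Theorem 1.** *There is a separable unital operator algebra that is left primitive but not right primitive.*

*Proof.* By Lemma 1, $\mathcal A$ is isomorphic to a separable unital operator algebra. It is left primitive by Lemma 2. The ideals $\mathcal I_n$ are nonzero, so by Lemma 4 no simple right module is faithful. ∎

A singly generated algebra is commutative, so the number of generators in the next statement is the least possible.

**Corollary.** *There are two operators on a separable Hilbert space such that the unital operator algebra they generate is left primitive but not right primitive.*

*Proof.* Identify $\mathcal A$ with $\theta(\mathcal A)\subset B(H)$, and let $e_{ij}$ $(i,j\ge1)$ be the matrix units on $l^2$. Let $\mathcal B\subset B(l^2\otimes H)$ be the closed span of the identity and the operators $e_{ij}\otimes a$ with $a\in\mathcal A$. Put $p=e_{11}\otimes1$, and identify $p\mathcal Bp$ with $\mathcal A$.

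If $M$ were a faithful simple right $\mathcal B$-module, then $Mp$ would be a faithful simple right $\mathcal A$-module. So $\mathcal B$ is not right primitive.

Let $\mathcal L\subset\mathcal A$ be the annihilator of the vector $\xi$ from Lemma 2. Then $\mathcal L+\mathcal I=\mathcal A$ for every nonzero ideal $\mathcal I$ of $\mathcal A$. The left ideal $\mathcal L'=\mathcal B\mathcal L+\mathcal B(1-p)$ is proper, since $p\mathcal L'p=\mathcal L$. Every nonzero ideal $\mathcal J$ of $\mathcal B$ has $p\mathcal Jp\ne0$, so $\mathcal L'+\mathcal J=\mathcal B$. A maximal left ideal containing $\mathcal L'$ therefore contains no nonzero ideal, and $\mathcal B$ is left primitive.

For the generators, take a dense sequence $(b_i)$ in the operator norm unit ball of $\mathcal A$, and let
$$d=\sum_{i\ge1}4^{-i}e_{ii}\otimes(1+\tfrac12b_i).$$
The spectrum of $d$ lies in the union of $\{0\}$ and the disjoint closed discs with centers $4^{-i}$ and radii $4^{-i}/2$. This compact set has connected complement. By Runge's theorem, the Riesz idempotents $e_{ii}\otimes1$ are limits of polynomials in $d$, and hence so are the operators $e_{ii}\otimes b_i$. If $q$ is a rank one operator on $l^2$ with no zero matrix entry, then $d$ and $q\otimes1$ generate $\mathcal B$. ∎

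## 3. The regular example

Let $\mathbf k$ be any field. A $\mathbf k$-algebra is *locally matricial* if every finite subset lies in a subalgebra that is a finite product of full matrix algebras over $\mathbf k$. Such an algebra is von Neumann regular.

The matrix algebras below, indexed by the finite subsets of an uncountable set, come from Katsura's AF version [14] of Weaver's example. What is new is the way they multiply. We use the move-to-front maps familiar from the Tsetlin library (see [5]), which make Weaver's countability obstruction operate on one side only.

Let $\Lambda$ be a set of cardinality $\aleph_1$, and let $V$ be the vector space whose basis is the set of all linear orders of $\Lambda$. Suppose $G\subset\Lambda$ is finite, $\sigma$ is a linear order of $G$, and $\omega$ is a linear order of $\Lambda$. Write $\sigma\omega$ for the order that lists $G$ first, according to $\sigma$, and then lists $\Lambda\setminus G$ according to $\omega$. For linear orders $\sigma,\tau$ of $G$, define an operator on $V$ by
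$$e_{\sigma,\tau}\,\omega=\begin{cases}\sigma\omega&\text{if }\omega|_G=\tau,\\0&\text{otherwise.}\end{cases}$$
For fixed $G$ these operators are matrix units. They span an algebra $\mathcal R_G\cong M_{|G|!}(\mathbf k)$ with unit $p_G=\sum_\sigma e_{\sigma,\sigma}$. The operator $p_\emptyset$ is the identity of $V$.

We have
$$\mathcal R_G\mathcal R_{G'}\subset\mathcal R_{G\cup G'}.\tag{8}$$
Indeed, whether $e_{\sigma,\tau}e_{\sigma',\tau'}\omega$ vanishes depends only on $\omega|_{G\cup G'}$. When it does not vanish it equals $\rho\omega$, where $\rho$ lists $G$ according to $\sigma$ and then $G'\setminus G$ according to $\sigma'$. So the product is a sum of operators $e_{\rho,\upsilon}$.

Thus $\mathcal R=\sum_G\mathcal R_G$ is a unital algebra. It is the directed union of the finite dimensional subalgebras
$$\mathcal R(F)=\sum_{G\subset F}\mathcal R_G\qquad(F\subset\Lambda\text{ finite}).$$
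List the subsets of $F$ in order of decreasing size. By (8), the partial sums form a chain of ideals of $\mathcal R(F)$ whose successive quotients are zero or full matrix algebras. An ideal with its own unit is a direct factor, so by induction $\mathcal R(F)$ is a product of full matrix algebras. Hence $\mathcal R$ is locally matricial.

**Lemma 5.** *The algebra $\mathcal R$ is right primitive.*

*Proof.* We first show that every nonzero ideal contains some $p_G$. Let $a=\sum_{G\subset F}a_G$ be nonzero, with $a_G\in\mathcal R_G$. Choose $G_0$ and an order $\tau$ of $G_0$ such that column $\tau$ of $a_{G_0}$ is nonzero. Take $\gamma\notin F$. Let $\omega$ list $\gamma$ first, then $F$ in an order extending $\tau$, and then the rest of $\Lambda$.

The vector $a_G\omega$ is a combination of orders in which the set of predecessors of $\gamma$ is exactly $G$. So there is no cancellation between different sets $G$. Since $a_{G_0}\omega\ne0$, we get $a\omega\ne0$. With $F'=F\cup\{\gamma\}$ we have $p_{F'}\omega=\omega$. Hence $ap_{F'}$ is a nonzero element of the simple algebra $\mathcal R_{F'}$, and the ideal generated by $a$ contains $p_{F'}$.

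Let $\varepsilon$ be the functional on $V$ that takes the value $1$ at every order. Each $p_G$ sends orders to orders, so $\varepsilon p_G=\varepsilon$. The right ideal $\sum_G(1-p_G)\mathcal R$ is therefore annihilated by $\varepsilon$, and so it is proper. A maximal right ideal containing it contains no $p_G$, and hence no nonzero ideal. The corresponding simple right module is faithful. ∎

**Lemma 6.** *The algebra $\mathcal R$ is not left primitive.*

*Proof.* Suppose $M$ is a faithful simple left module, and fix a nonzero $m\in M$. For each $\alpha\in\Lambda$, the sum $\sum_{G\ni\alpha}\mathcal R_G$ is a nonzero ideal by (8). So there are a finite set $F_\alpha\ni\alpha$ and an element
$$x_\alpha\in\sum_{\alpha\in G\subset F_\alpha}\mathcal R_G\qquad\text{with}\qquad x_\alpha m=m .$$
Let $\Lambda_0\subset\Lambda$ be countably infinite. Choose $\beta$ outside the countable set $\bigcup_{\alpha\in\Lambda_0}F_\alpha$, and then choose $\alpha\in\Lambda_0\setminus F_\beta$.

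Since $\beta\notin F_\alpha$, the range of $x_\alpha$ on $V$ lies in the span of the orders in which $\alpha$ precedes $\beta$. Since $\alpha\notin F_\beta$, the range of $x_\beta$ lies in the span of the orders in which $\beta$ precedes $\alpha$. With $F=F_\alpha\cup F_\beta$, it follows that
$$x_\alpha\mathcal R(F)\cap x_\beta\mathcal R(F)=0 .$$
As $\mathcal R(F)$ is semisimple, it has a right module endomorphism that fixes the first of these right ideals and kills the second. This endomorphism is left multiplication by some $y\in\mathcal R(F)$, so $yx_\alpha=x_\alpha$ and $yx_\beta=0$. But then
$$m=x_\alpha m=yx_\alpha m=ym=yx_\beta m=0,$$
a contradiction. ∎

**Theorem 2.** *Over every field there is a unital locally matricial algebra of dimension $\aleph_1$ that is left primitive but not right primitive. No unital locally matricial algebra of smaller dimension has this property.*

*Proof.* By Lemmas 5 and 6, the opposite algebra of $\mathcal R$ is left primitive and not right primitive. It is locally matricial, and its dimension is at most $\aleph_1$.

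A locally matricial algebra of countable dimension is the union of an increasing sequence of finite dimensional semisimple algebras. Every nonzero ideal contains one of their countably many minimal central idempotents. By [10], a prime regular ring is primitive on both sides if it has a countable family of nonzero ideals such that every nonzero ideal contains a member of the family. So there is no example of countable dimension, and in particular $\dim\mathcal R=\aleph_1$. ∎

&nbsp;

[1] G. Abrams, J. P. Bell and K. M. Rangaswamy, On prime nonprimitive von Neumann regular algebras, *Trans. Amer. Math. Soc.* **366** (2014), 2375–2392.

[2] G. Abrams and M. Tomforde, A class of C\*-algebras that are prime but not primitive, *Münster J. Math.* **7** (2014), 489–514.

[3] G. M. Bergman, A ring primitive on the right but not on the left, *Proc. Amer. Math. Soc.* **15** (1964), 473–475.

[4] F. F. Bonsall and J. Duncan, *Complete Normed Algebras*, Springer (1973).

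[5] K. S. Brown, Semigroups, rings, and Markov chains, *J. Theoret. Probab.* **13** (2000), 871–938.

[6] M. J. Crabb, A new prime C\*-algebra that is not primitive, *J. Funct. Anal.* **236** (2006), 630–633.

[7] H. G. Dales, *Banach Algebras and Automatic Continuity*, Oxford University Press (2000).

[8] J. Dixmier, Sur les C\*-algèbres, *Bull. Soc. Math. France* **88** (1960), 95–112.

[9] O. I. Domanov, A prime but not primitive regular ring, *Uspekhi Mat. Nauk* **32** (1977), no. 6, 219–220.

[10] J. W. Fisher and R. L. Snider, Prime von Neumann regular rings and primitive group algebras, *Proc. Amer. Math. Soc.* **44** (1974), 244–250.

[11] N. Jacobson, *Structure of Rings*, American Mathematical Society (1956).

[12] A. V. Jategaonkar, A counter-example in ring theory and homological algebra, *J. Algebra* **12** (1969), 418–440.

[13] I. Kaplansky, *Algebraic and Analytic Aspects of Operator Algebras*, American Mathematical Society (1970).

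[14] T. Katsura, Non-separable AF-algebras, in *Operator Algebras: The Abel Symposium 2004*, Springer (2006), 165–173.

[15] M. Reed and B. Simon, *Methods of Modern Mathematical Physics I: Functional Analysis*, revised edition, Academic Press (1980).

[16] N. Weaver, A prime C\*-algebra that is not primitive, *J. Funct. Anal.* **203** (2003), 356–361.
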